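# Embedded plane curves can become singular under the curve diffusion flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there are smooth Jordan curves whose curve diffusion flow develops a curvature singularity in finite time. They fill a nonempty open set. They can be obtained from any smooth Jordan curve, including the circle, by a modification of arbitrarily small length. Thus the analogue of the Gage–Hamilton–Grayson theorem fails for surface diffusion in the plane.

## 1. Introduction

The curve diffusion flow moves an immersed plane curve with normal velocity $-k_{ss}$, where $k$ is curvature and $s$ is arclength. It decreases length and preserves signed area. A smooth closed curve has a unique maximal smooth flow, with lifespan $T_{\max}$. If $T_{\max}<\infty$, then $\int k^2ds$ blows up [Ch, DKS].

**Previous results.** Curves close to a circle flow for all time and converge to a circle [EG, EMS]. Wheeler [W1] proved this for rotation number one, assuming that both the isoperimetric deficit and $K_{\rm osc}=L\int(k-\bar k)^2ds$ are small. Miura and Okabe [MO] extended his theorem to symmetric multiply winding curves. Every immortal closed flow converges to a possibly multiply covered circle [W2].

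Finite-time singularities of closed curves were found by Polden [P], Chou [Ch] and Escher–Ito [EI]. There are also self-shrinking examples [E+, AW]. In all these results the length, area and rotation number are incompatible with convergence to a covered circle. No such obstruction exists for a Jordan curve. Miura and Rupp [MR] proved blow-up for complete curves with finite direction energy and nonzero rotation number. In $\mathbb R^3$, Wheeler [W3] recently constructed embedded surfaces that pinch off, by a mechanism that uses the second principal curvature.

Wheeler [W1] raised the question of singularities in rotation number one. For immersed curves, nonpositive signed area gives examples. Embedded curves can develop self-intersections [GI], but the flow continues smoothly through these. To my knowledge, it has remained open whether an embedded initial curve can ever become singular. For curve shortening flow, embeddedness excludes every singularity other than a round point [GH, Gr].

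**Theorem 1.** *Let $\Sigma$ be a smooth Jordan curve and let $\epsilon>0$. One can replace an arc of $\Sigma$ of length less than $\epsilon$ by another arc of length less than $\epsilon$ to obtain a smooth Jordan curve $\gamma_0$ with the following property. Every curve in some $C^\infty$-neighbourhood of $\gamma_0$ has $T_{\max}<\epsilon$.*

When $\Sigma$ is a circle, the examples lie in an arbitrarily thin annulus and have isoperimetric ratio arbitrarily close to one. So the hypothesis on $K_{\rm osc}$ in [W1] cannot be replaced by embeddedness.

Giga's conjecture (see [W2]) asserts that a flow which is embedded *at all times* is immortal. Theorem 1 shows that its hypothesis cannot be weakened to initial embeddedness. We do not decide that conjecture, and we do not identify the location or type of the first singularity.

**Method.** We construct a smooth noncompact flow that turns an embedded spiral into a curve containing a coil with turning of order $n^5$ and length $O(n^2)$. Such a coil cannot survive for unit time if the curve on both sides of it stays regular. We attach a thin ribbon along a long piece of the spiral to a large copy of $\Sigma$. We cannot follow the evolution of the ends of the ribbon. Two local estimates, which need no curvature bounds at those ends, show that they can neither prevent the coil from forming nor unwind it.

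## 2. Small loss of length implies regularity

Write $\tau=(\cos\theta,\sin\theta)$, $\nu=\tau^\perp$, $k=\theta_s$ and $a\times b=\det(a,b)$. We parametrise every flow so that
$$\gamma_t=-k_{ss}\nu-kk_s\tau .$$
For a velocity $V\nu+W\tau$ one has $\partial_t\,ds=(W_s-kV)ds$ and $\theta_t=V_s+kW$. Hence
$$\partial_t\,ds=-k_s^2\,ds,\qquad \theta_t=-k_{sss}-k^2k_s,\qquad k_t=-k_{ssss}-k^2k_{ss}-kk_s^2. \tag{1}$$
An *arc* of a flow means a fixed parameter interval. By (1), every arc gets shorter. Its *loss* over a time interval is the decrease of its length, which equals $\iint k_s^2\,ds\,dt$.

Put $m=|k|+|k_s|^{1/2}+|k_{ss}|^{1/3}$. If $x$ is arclength measured from a fixed parameter value $p$, then
$$k_t+k_{xxxx}=-k^2k_{xx}-kk_x^2+k_x\int_0^xk_x^2 .$$
The right side has order two. Interior $L^q$ and Schauder estimates for $\partial_t+\partial_x^4$, up to the initial time [So], therefore give the following.

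**(S)** Let $j\ge4$. Suppose that, within arclength $r$ of $p$, we have $m\le A$ throughout a time interval, and $|\partial_s^ik|\le K$ for $i\le j+1$ initially. Then $|\partial_s^ik|\le C(A,K,r,j)$ for $i\le j$ within arclength $r/2$ of $p$, throughout that interval.

**Lemma 2.** *Given $K,H\ge1$, there are $\varepsilon,C>0$ with the following property. Let a flow be smooth on $[0,H]$. Let $I$ be an arc of initial length $1$ on which initially $|\partial_s^ik|\le K$ for $i\le10$. If the loss of $I$ is at most $\varepsilon$, then $|\partial_s^ik|\le C$ for $i\le9$ on the middle half of $I$, for all $t\in[0,H]$.*

*Proof.* Parametrise $I$ by initial arclength $u\in[0,1]$. Loss defines a measure $\mu$ on $I$. By the weak maximal inequality, there are $a\in[0,\frac18]$ and $b\in[\frac78,1]$ such that $\mu(J)\le20\varepsilon|J|$ for every interval $J\subset I$ containing $a$ or $b$.

On $[a,b]$ set $d(u)=\min(u-a,b-u)$. Initially $d\,m\le 3K/2$. Suppose that $d\,m\le4K$ up to time $t_1$. We show that then $d\,m\le3K$ up to time $t_1$.

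Fix $u\in(a,b)$ and put $r=d(u)$. The arc $[u-r/2,u+r/2]$ loses at most $30\varepsilon r$, so both its halves keep length at least $r/4$. On it, $m\le8K/r$. Rescale space by $r^{-1}$ and time by $r^{-4}$. By (S), on $|x|\le\frac18$ the functions $\partial_x^ik$ for $i\le9$ and $\partial_t\partial_x^ik$ for $i\le5$ are bounded by $C(K)$. Also $\iint k_x^2\le30\varepsilon$ there.

Fix $\delta>0$. At rescaled times $t\ge\delta$, interpolation shows that $\partial_x^ik$, $1\le i\le4$, tends to zero uniformly as $\varepsilon\to0$. At rescaled times $t\le\delta$, these functions are within $C\delta$ of their initial values. Since $\delta$ is arbitrary, scaling back gives
$$|\partial_s^ik(u,t)|\le K+o(1)\,d(u)^{-i-1}\qquad(i=1,2),$$
where $o(1)\to0$ as $\varepsilon\to0$.

At $u=\frac12$ we have $r\ge\frac38$. The same estimates and the equation for $k_t$ give $|k(\frac12,t)|\le K+o(1)$. Integrating $k_s$ from this point, and using $ds\le du$, gives $|k|\le\frac32K+o(1)/d$. Thus $d\,m\le\frac74K+o(1)\le3K$.

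By continuity, $d\,m\le4K$ on all of $[0,H]$. The bounds from (S) now prove the lemma, since $d\ge\frac18$ on the middle half. ∎

## 3. A bound on loss that is independent of total length

We use a relative energy $\int(1-\xi\cdot\tau)\,ds$, in the spirit of [FHLS, KL]. For constant $\xi$ it is the direction energy of [MR]. The two sides of a thin ribbon have opposite tangents, so no planar field with controlled derivatives can follow both. We separate them by lifting to $\mathbb R^3$, with swept area as third coordinate. Such Legendrian lifts were used for curve shortening in [DHW].

Define $\zeta$, up to a constant, by
$$\zeta_s=\gamma\times\tau,\qquad \zeta_t=\gamma\times\gamma_t+2k_s .$$
These equations are compatible because $\tau\times\gamma_t=-k_{ss}$. On an arc, $\zeta$ is real valued. On a closed curve of area $A$, it takes values in $\mathbb R/2A\mathbb Z$.

For $a\in\mathbb R^2$, let $\nabla_a=a\cdot\partial_x+(x\times a)\partial_\zeta$, acting on functions of $(x,\zeta)\in\mathbb R^2\times\mathbb R$. Along the lift, $\partial_s=\nabla_\tau$ and $\partial_t=\nabla_{\gamma_t}+2k_s\partial_\zeta$. Given an $\mathbb R^2$-valued field $\xi(x,\zeta)$, define $\omega$ and $\eta$ by
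$$\omega=\nabla_a\xi\cdot a^\perp-\nabla_{a^\perp}\xi\cdot a,\qquad \eta\cdot a=\nabla_a\omega-2\xi_\zeta\cdot a\qquad(|a|=1).$$
The function $\omega$ does not depend on $a$. We have
$$\partial_t(\xi\cdot\gamma_u)-\partial_u(\xi\cdot\gamma_t)=(\omega k_{ss}+2k_s\,\xi_\zeta\cdot\tau)|\gamma_u|.$$
So, with $e=1-\xi\cdot\tau$ and $E=\int_Ie\,ds$,
$$E'=-\int_Ik_s^2\,ds+\int_Ik_s\,\eta\cdot\tau\,ds-\big[\xi\cdot\gamma_t+\omega k_s\big]_{\partial I}. \tag{2}$$

We build $\xi$ from two kinds of fixed curves. Let $K\ge1$.

A *rail* is a smooth map $\Gamma:[p-1,q+1]\to\mathbb R^2$, with $q\ge p+2$ and an orientation $\mathbf t=\pm\Gamma'/|\Gamma'|$, such that
$$\Gamma\times\Gamma'=1,\qquad\|\Gamma\|_{C^4}\le K,\qquad\int(\partial_sk_\Gamma)^2d\zeta\le K .$$
Its *tube* is $\{\zeta\in[p-1,q+1],\ |x-\Gamma(\zeta)|\le1/K\}$. In the tube set
$$\xi=\chi(\zeta)\,\alpha\,\mathbf t(\zeta),\qquad \alpha=(1-K^2|x-\Gamma(\zeta)|^2)_+^4 .$$
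Here $0\le\chi\le1$ is a standard cutoff, supported in $[p,q]$ and equal to $1$ on $[p+1,q-1]$.

A *loop* is an oriented smooth Jordan curve $\Gamma$ with an embedded tubular neighbourhood of radius $2$, such that $\|k_\Gamma\|_{C^4}\le K$ and $L_0\sup(\partial_sk_\Gamma)^2\le K$. Here $L_0$ is the initial length of the flow. Its tube is $\{\operatorname{dist}(x,\Gamma)\le1\}$, with $\zeta$ arbitrary. There set $\xi=(1-\operatorname{dist}^2)^4\,\mathbf t$, where $\mathbf t$ is the tangent at the nearest point.

Outside the tubes set $\xi=0$. Then $0\le e\le2$.

**Lemma 3.** *Let a flow be smooth on $[0,H]$. Let $I$ be either the whole closed curve or an arc at whose endpoints $m\le K$ at all times. Let $\xi$ be built from at most two rails and at most one loop, with disjoint tubes. In the closed case, the rail tubes are required to embed disjointly modulo $2A$. Then the loss of $I$ is at most $C(K,H)(1+E(0))$.*

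*Proof.* In the tube of a rail,
$$|\gamma-\Gamma(\zeta)|^2+|\tau-\mathbf t|^2\le Ce. \tag{3}$$
At a point $(\Gamma(\zeta),\zeta)$ with $\zeta\in[p+1,q-1]$, the function $|\xi|$ is maximal. So all first derivatives of $\xi$ there are orthogonal to $\mathbf t$. Moreover, $\nabla_{\mathbf t}$ is differentiation along the lifted rail. Hence $\omega=k_\Gamma$ and $\eta\cdot\mathbf t=\partial_sk_\Gamma$ at such points.

Let $b(\zeta)$ be $(\partial_sk_\Gamma)^2$ plus a bounded continuous nonnegative function that has bounded integral and equals $1$ on the two end intervals of length $2$. Since $\eta$ is Lipschitz, (3) gives
$$(\eta\cdot\tau)^2\le C(b+e)\quad\text{in the tube}. \tag{4}$$

To bound the integral of $b$, put $\psi=\pm\tilde\chi(\zeta)\,\alpha\int_p^\zeta b$. The sign is that of the orientation, and $\tilde\chi$ is a cutoff equal to $1$ on $[p,q]$ and supported in $(p-1,q+1)$. Then $|\psi|\le C$. By (3),
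$$\zeta_s=\pm|\Gamma'|^{-1}+O(\sqrt e),\qquad \tau-\Gamma'\zeta_s=O(\sqrt e),\qquad \alpha_s=O(e).$$
Thus $\psi_s\ge b/(2K)-Ce$ in the part of the tube where $\zeta\in[p,q]$. The same inequality holds in the rest of the tube, because $e=1$ there. Outside the tube $\psi=0$. Integrating over $I$ gives $\int_{\rm tube}b\,ds\le C(1+E)$.

For a loop, (4) holds in the same way with the constant $b=\sup(\partial_sk_\Gamma)^2$, whose integral is at most $K$.

Hence $\int_I(\eta\cdot\tau)^2ds\le C(1+E)$. The boundary terms in (2) are bounded, so
$$E'+\tfrac12\int_Ik_s^2\,ds\le C(1+E).$$
Gronwall's inequality finishes the proof. ∎

## 4. Proof of Theorem 1

When $k>0$, we may use $\theta$ as coordinate. From now on, primes on functions of $\theta$ denote $\partial_\theta$. By (1), the radius of curvature $\rho=1/k$ satisfies
$$\rho_t=BF(\rho),\qquad B=1+\partial_\theta^2,\qquad F(\rho)=k_{ss}=\tfrac12k\,(k^2)''. \tag{5}$$
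The following is proved in Section 5.

**Proposition 4.** *For all large $n$, with $T=n^{12}$, there is a smooth positive solution of (5) on $\mathbb R\times[-T/2,0]$ for which $\rho$, $1/\rho$ and all derivatives are bounded. With $c,C>0$ independent of $n$, it has these properties.*

*(a) At $t=-T/2$ and at $t=0$: $\rho\le C$, $\int\rho'^2d\theta\le C$ and $\int|\rho''|\,d\theta\le n^{-1/2}$.*

*(b) At $t=-T/2$: $\rho\ge c$ and $\rho'>0$.*

*(c) At $t=0$ there is an interval $\mathcal J$, the* core*, with*
$$|\mathcal J|\ge cn^5,\qquad\int_{\mathcal J}\rho\,d\theta\le Cn^2,\qquad\int_{\mathcal J}\rho^2d\theta\ge n^2 .$$
*Outside $\mathcal J$, we have $\rho\ge c$ and $|\partial_\theta^j\rho|\le C$ for $j\le20$.*

At either time in (a), let $h=\rho-\int_{-\infty}^\theta\sin(\theta-\vartheta)\rho''(\vartheta)\,d\vartheta$. Then $h+h''=\rho$. The curve $\gamma=h'\tau-h\nu$ has radius of curvature $\rho$, and
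$$|\gamma|\le C,\qquad\gamma\times\tau=h=\rho+O(n^{-1/2}). \tag{6}$$

Fix a large $n$. A second parameter $N$ will tend to infinity. In Steps 1 and 2, constants may depend on $n$ and $\Sigma$, but not on $N$.

### Step 1. The initial curves

Let $S(u)$ be the curve (6) at time $-T/2$, parametrised by arclength. By (b) and the Tait–Kneser theorem [GTT], its osculating discs are strictly nested. So $S$ is injective. Also, $S([-N,N])$ misses the open osculating disc at $-N$ and lies in the closed osculating disc at $N$.

By (6), we can reparametrise $S$ by $\zeta=\int_0^uS\times S_u$. Call the result $\Gamma$. Since $|\Gamma_\zeta|\ge c$ and $|\Gamma_{\zeta\zeta}|\le C$, there is a small $\beta_0>0$ such that
$$|\Gamma(\zeta)-\Gamma(\zeta-\beta)|\ge c|\beta|\qquad(|\beta|\le2\beta_0). \tag{7}$$

Form a smooth Jordan domain from three pieces.

* The ribbon between $S$ and $S+\delta_N\nu$, for $|u|\le N$. Here $\delta_N\le N^{-2}$ is so small that the ribbon is embedded.
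* A disc of area $3\beta_0/4$ at the centre of the innermost osculating disc. It is joined to the inner end of the ribbon by a very thin neck of bounded length.
* The interior of a translate of $N^2\Sigma$. We place it so that the origin lies on an exterior normal, at a large fixed distance. It is joined to the outer end of the ribbon by a thin neck of bounded length.

Let $\gamma_0^N$ be the positively oriented boundary. Normalise its lift so that the side $S$ lifts to the graph of $\Gamma$. Passing around the small disc changes $\zeta$ by twice the enclosed area. So the other side lifts, up to an error $O(N\delta_N)$, to the graph of $\Gamma(\cdot-\beta)$ with the opposite orientation, where $\beta_0\le|\beta|\le2\beta_0$.

Use the corresponding pieces of these two graphs as rails, and the copy of $N^2\Sigma$ as the loop. By (a), (6) and (7), they satisfy the hypotheses of Lemma 3 with $K$ independent of $N$. The period $2A\asymp N^4$ exceeds the $\zeta$-range of the rails, which is $O(N)$.

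Apart from a set of bounded length, $e=0$ on the loop and on $S$, and $e=O(N^2\delta_N^2)$ on the other side of the ribbon. Hence $E\le C$.

Choose a $C^\infty$-neighbourhood $\mathcal U_N$ of $\gamma_0^N$ so small that each of its members:

* is embedded and satisfies the hypotheses of Lemma 3, with $E\le C+1$;
* contains an arc, with arclength $u\in[-N,N]$, whose curvature is within $1/N$ of that of $S$ in $C^N$.

**Claim.** *For all large $N$, every curve in $\mathcal U_N$ has $T_{\max}\le H:=T/2+1$.*

The theorem follows by scaling by $N^{-2}$. The modification of $\Sigma$ then has length $O(1/N)$, and the lifespan is at most $HN^{-8}$.

Suppose the Claim is false. Then, along a sequence $N\to\infty$, there are smooth flows $\gamma^N$ on $[-T/2,1]$ that start in $\mathcal U_N$. By Lemma 3,
$$\text{the total loss of }\gamma^N\text{ is at most }C_*,\text{ independently of }N. \tag{8}$$

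### Step 2. The coil forms

Pass to a subsequence along which the loss measures on $[-N,N]$ converge vaguely to a measure $\mu$ on $\mathbb R$. By (8), $\mu$ is finite. Let $\varepsilon$ be given by Lemma 2 for $H$ and the initial curvature bounds. Choose $U$ such that $\mu([u-1,u+1])<\varepsilon$ for $|u|\ge U$. By Lemma 2, there is $C_0$ such that $m\le C_0$ at all times, on each compact subset of $\{|u|\ge U\}$, once $N$ is large.

Parametrise the solution of Proposition 4 according to (1), and call it the model. We show that the pairs $(k,|\gamma_u|)$ of $\gamma^N$ converge locally smoothly to that of the model, up to time $0$.

This holds at time $-T/2$. Suppose it holds up to a time $t_1<0$. Let $A_0$ exceed both $C_0$ and $1+\sup m$ for the model. As long as $m\le2A_0$ on $[-U,U]$, the same bound holds on $[-U-1,U+1]$, and $|\gamma_u|$ is bounded below there by (1). Then (S) bounds the time derivatives of $k,k_s,k_{ss}$ on $[-U,U]$. Consequently, for large $N$, the bound $m\le2A_0$ persists until time $t_2=\min(t_1+\delta,0)$, with $\delta>0$ independent of $t_1$ and $N$.

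By (S), subsequences converge locally smoothly on $\mathbb R\times[t_1,t_2]$. Every limit has uniformly bounded derivatives of curvature. After decreasing $\delta$, its curvature is also bounded below by a positive constant. It therefore gives a solution of (5) that agrees with the model at $t_1$.

The difference of these two solutions is bounded and solves a linear uniformly parabolic equation with smooth bounded coefficients. The $L^2$ energy estimate with weight $(1+\theta^2)^{-1}$ shows that it vanishes. The parametrisations agree by the equation for $\theta_t$. Finitely many such steps reach time $0$.

Thus, after rigid motions, $\gamma^N(\cdot,0)$ converges locally smoothly to the curve (6) at time $0$.

### Step 3. The coil cannot survive

From now on losses refer to $[0,1]$, and distances are arclengths at time $0$. The constants $c,C$ are **independent of $n$** as well as of $N$. By (c), Lemma 2 applies to unit arcs outside the core, within any fixed distance of it, once $N$ is large. Its constant $\varepsilon$ is now independent of $n$.

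Put $D=n^3+C_*/\varepsilon+3$. By (8), on each side of the core there is a unit arc, at distance between $n^3$ and $D$, whose loss is at most $\varepsilon$. Let $I$ be the arc between their midpoints. By Lemma 2, $m\le C$ on $\partial I\times[0,1]$.

Take as new rails the two arms of the limit curve, from the core to well beyond distance $D$. By (a), (c) and (6), their constant $K$ is independent of $n$. Their $\zeta$-ranges are disjoint. Indeed, $\zeta$ increases along both arms, and across the core it changes by
$$\int_{\mathcal J}h\rho\,d\theta\ge n^2-Cn^{3/2}>0 .$$
On the relevant part of the limit curve, $e$ vanishes outside a set of length $Cn^2$. So $E(0)\le Cn^2$ for large $N$. By Lemma 3, the loss of $I$ is at most $Cn^2$.

Since $n$ is large, we can therefore find unit arcs with loss at most $\varepsilon$ on both sides of the core, now within distance $Cn^2$ of it. Let $I'$ be the arc between their midpoints. Its length is at most $Cn^2$ throughout $[0,1]$. At its endpoints, $k$ and $\theta_t$ are bounded by $C$, by Lemma 2 and (1). Hence
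$$\int_{I'}k\,ds\ge cn^5-C\qquad(0\le t\le1).$$
At each time, then, $k\ge cn^3$ somewhere on $I'$, while $|k|\le C$ at its ends. By Cauchy–Schwarz,
$$\int_{I'}k_s^2\,ds\ge cn^6/n^2=cn^4 .$$
So $I'$ loses at least $cn^4$, although its length was at most $Cn^2$. For large $n$ this is a contradiction. This proves the Claim and Theorem 1. ∎

## 5. Proof of Proposition 4

For slowly varying $\rho$, equation (5) is approximately $(\rho^2)_t=(\rho^{-2})''$. A classical change of variables [BK] turns this into the backward heat equation. We solve that equation explicitly and correct the solution to high order. We then remove the remaining error with a right inverse of the linearisation whose norm is polynomial in $n$. Such an inverse exists because we do not prescribe initial data.

Write $X\preceq Y$ if $X\le C(\log n)^CY$. The constant may depend on the number of derivatives and corrections involved, but not on $n$.

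### 5.1. The leading term

Let $G(z,a)=a^{-1/2}e^{-z^2/4a}$. On $\mathbb R\times[-T,0]$ define
$$v=v_0+n^3G(z,|t|+n^2)+n^5G(z,|t|+n^{-2}),\qquad v_0=e^{|t|\partial_z^2}\Big(3-\arctan\frac z{\sqrt T}\Big),$$
and $\lambda=(z^2+|t|+n^{-2})^{1/2}$. Then $v_t=-v_{zz}$, and
$$1\le v\le Cn^6,\qquad\lambda v\ge cn,\qquad|\partial_z^i\partial_t^jv|\preceq\lambda^{-i-2j}v. \tag{9}$$

The second inequality holds because $\lambda\ge1/n$, and $v\ge cn^2$ where $\lambda\le n$. For the third, note first that $|\partial_z^iv_0|\le C\sqrt T(z^2+T)^{-(i+1)/2}$ for $i\ge1$. Each Gaussian term $g$ satisfies $\lambda^i|\partial_z^ig|\le C(1+z^2/a)^ig$. This is $\preceq g$ if $z^2/a\le100\log n$, and is bounded otherwise.

We also have $-\partial_zv_0\ge c\sqrt T/(z^2+T)$. At $t=-T/2$, the Gaussian terms are $O(1/n)$ and their derivatives are $O(n^5/(z^2+T))$. Since $\sqrt T=n^6$,
$$v\le C,\qquad -v_z\ge c\sqrt T\lambda^{-2}\qquad\text{at }t=-T/2. \tag{10}$$

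Define the coordinate $\theta$ by $\theta_z=v$, $\theta_t=-v_z$ and $\theta(0,0)=0$. The Gaussians are even, so $|\theta(0,t)|\le Cn^6$. Therefore
$$|z|\le|\theta|+Cn^6,\qquad|\theta|\le C(|z|+n^6). \tag{11}$$
We have $\partial_\theta=v^{-1}\partial_z$. The time derivative at fixed $\theta$ is $D_t=\partial_t+(v_z/v)\partial_z$. Direct calculation gives $D_t(1/v)=v''$.

### 5.2. Corrections

Put $\rho^2=(1+y)/v$. Then
$$2v\rho\,\big(D_t\rho-BF(\rho)\big)=\mathcal Ly-\mathcal Q(y), \tag{12}$$
where
$$\mathcal Ly=y_t+y_{zz}+2\Big(\frac{v_z}vy\Big)_z,\qquad \mathcal Q(y)=v\Big(\frac{vy^2}{1+y}\Big)''+2v\rho\,F(\rho)'' .$$
Let $S^l$ be the class of $n$-dependent smooth functions with $|\partial_z^i\partial_t^jf|\preceq\lambda^{-l-i-2j}$ for all $i,j$.

**Lemma 5.** *For $f\in S^2$ there is $y\in S^0$ with $\mathcal Ly=f$ and $y(\cdot,0)=0$.*

*Proof.* Let $\tilde f=\int_0^zf$, so that $|\tilde f|\preceq(|t|+n^{-2})^{-1/2}$. Set
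$$Z(t)=-\frac1{v(t)}\int_t^0e^{(t'-t)\partial_z^2}(v\tilde f)(t')\,dt' .$$
Then $Z_t+Z_{zz}+2(v_z/v)Z_z=\tilde f$, so $y=Z_z$ solves the problem. The heat kernel is positive and $e^{(t'-t)\partial_z^2}v(t')=v(t)$. Hence $|Z|\preceq\lambda$.

To estimate derivatives at $(z_0,t_0)$, put $\lambda_0=\lambda(z_0,t_0)$ and $r=\lambda_0(\log n)^{-C}$. Work in the cylinder $|z-z_0|\le r$, $t_0\le t\le\min(t_0+r^2,0)$, where $\lambda\asymp\lambda_0$. The function $Z+\int_t^0\tilde f(z_0,t')\,dt'$ has size $\preceq\lambda_0$ and vanishes at $t=0$. It solves the same equation with source $\int_{z_0}^zf$.

Rescale the cylinder to unit width and reverse time. For $C$ large, (9) shows that the drift and any prescribed number of its derivatives are bounded by $1$. The rescaled source and its derivatives are $\preceq\lambda_0$. Schauder estimates give $y\in S^0$. ∎

By (9), $\partial_\theta^j(v^af)\in v^{a-j}S^{l+j}$ for $f\in S^l$, and $v^{-2}S^4\subset n^{-2}S^2$. It follows that $\mathcal Q(0)\in n^{-2}S^2$. It also follows that, for $y,\tilde y\in n^{-2}S^0$,
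$$y-\tilde y\in n^{-p}S^0\quad\Longrightarrow\quad\mathcal Q(y)-\mathcal Q(\tilde y)\in n^{-p-2}S^2 .$$
The first term of $\mathcal Q$ gains $n^{-2}$ because it is quadratic. The second gains it from the factor $v^{-2}$.

Starting from $y_0=0$, use Lemma 5 to solve $\mathcal Ly_{j+1}=\mathcal Q(y_j)$. Then $y_j\in n^{-2}S^0$ and $y_j-y_{j-1}\in n^{-2j}S^0$.

Any $y\in S^0$ that vanishes at $t=0$ also satisfies
$$|\partial_z^iy|\preceq T\lambda^{-2-i}. \tag{13}$$
For $z^2\le T$ this is immediate. For $z^2\ge T$ it follows by integrating $\partial_z^iy_t$.

Fix $J\ge40$, to be chosen, and put $\rho_a=((1+y_J)/v)^{1/2}$. From now on we use the coordinates $(\theta,t)$, and we write $k=1/\rho_a$, $F=F(\rho_a)$ and $R=\partial_t\rho_a-BF$.

For $y=y_J$, the right side of (12) is $\mathcal Q(y_{J-1})-\mathcal Q(y_J)$. So (13) gives $|\partial_\theta^iR|\preceq n^{-2J}T\lambda^{-4}$. By (11), $1+|\theta|\le Cn^7\lambda$. Hence
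$$|\partial_\theta^iR|\preceq n^{40-2J}(1+|\theta|)^{-4}. \tag{14}$$
Moreover, $k^2\asymp v$ and $|\partial_\theta^jk|\preceq(\lambda v)^{-j}k$. With $\delta=n^{-1/2}$, and $n$ large depending on $J$, we obtain
$$\tfrac12\le k\le Cn^3,\qquad|\partial_\theta^jk|\le\delta^jk\quad(1\le j\le100),\qquad\int_{-T}^0\sup_\theta|F'/k|^2dt=o(1). \tag{15}$$
The last statement follows from $|F'/k|\preceq v(\lambda v)^{-3}\le Cn^{-2}\lambda^{-1}$.

In what follows, **exponents in bounds $n^C$ do not depend on $J$.**

### 5.3. A polynomially bounded right inverse

The linearisation of $F$ at $\rho_a$, and its formal adjoint, are
$$M\sigma=-k(k^3\sigma)''-kF\sigma,\qquad M^*\varphi=-k^3(k\varphi)''-kF\varphi .$$
Let $P=\partial_t-BM$. Write $\|\cdot\|_j$ for the norm of $L^2(-T,0;H^j(\mathbb R))$, and $\|\cdot\|=\|\cdot\|_0$.

**Lemma 6.** *For $w\in C_c^\infty(\mathbb R\times(-T,0))$, we have $\|w\|\le n^C\|P^*w\|_{52}$.*

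*Proof.* Put $\varphi=Bw$ and $f=-P^*w=w_t+M^*\varphi$. We first show that $\varphi$ varies slowly, up to terms controlled by $f$. We then use the energy of the long-wave equation.

Let $X_j=\|k^2\partial_\theta^j\varphi\|$. By (15), for $j\le51$,
$$\partial_\theta^jM^*\varphi=-(k^4\partial_\theta^{j+1}\varphi)'+\sum_{i\le j+1}O(\delta^{j+2-i})\,k^4\partial_\theta^i\varphi .$$
Pair $\partial_\theta^jf$ with $\partial_\theta^j\varphi=B\partial_\theta^jw$. The term containing $w_t$ integrates to zero, because $B$ is symmetric and independent of time. With $x_j=\delta^{-j}X_j$ we get
$$x_{j+1}^2\le Cx_j\Big(\delta^{-j-2}\|f\|_j+\sum_{i\le j+1}x_i\Big).$$
By induction,
$$X_j\le C\delta^j\mathcal X\quad(j\le52),\qquad\text{where }\mathcal X=X_0+\delta^{-53}\|f\|_{52}. \tag{16}$$

Now put $a=k\varphi$ and $g=k^2a''$. We have $\varphi_t=Bf+B(k^3a''+Fa)$ and $k_t=-k^2(BF+R)$. In $a_t$ the terms $k\,a\,BF$ cancel, leaving
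$$k^{-2}a_t=g+\mathcal R,\qquad \mathcal R=k^{-1}(kg)''+k^{-3}Fg+2k^{-1}F'a'+k^{-1}Bf-R\varphi .$$
Consequently $\frac12\frac d{dt}\int a'^2d\theta=-\int g(g+\mathcal R)\,d\theta$. Since $a$ vanishes near $t=-T$,
$$\sup_t\|a'\|_{L^2(\mathbb R)}\le\|\mathcal R\|,\qquad\|g\|\le\|\mathcal R\|. \tag{17}$$

By (15) and (16), $\|\partial_\theta^{50}g\|\le Cn^3\delta^{52}\mathcal X=Cn^{-23}\mathcal X$. Interpolate $g'$ and $g''$ between $g$ and $\partial_\theta^{50}g$. Together with (14) and (15), this gives
$$\|\mathcal R\|\le\tfrac14\|g\|+\tfrac14\sup_t\|a'\|_{L^2(\mathbb R)}+Cn^{-23}\mathcal X .$$
By (17), $\|g\|+\|\mathcal R\|\le Cn^{-23}\mathcal X$. Therefore
$$X_0=\|ka\|\le Cn^3T\|a_t\|\le Cn^{3+12+6-23}\mathcal X=Cn^{-2}\mathcal X .$$
We absorb $X_0$ and obtain $\mathcal X\le n^C\|f\|_{52}$. Finally, $\|w\|\le T\|f-M^*\varphi\|\le n^C\|f\|_{52}$ by (16). ∎

On the time interval $(-T+1,0)$, define
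$$\mathbb Y=L^2_tH^{20},\qquad\mathbb X=L^2_tH^{24}\cap H^1_tH^{20}\subset C_tH^{22}.$$

**Corollary 7.** *The operator $P$ has a linear right inverse $\mathcal S:\mathbb Y\to\mathbb X$ of norm at most $n^C$.*

*Proof.* We use the standard duality argument for solvability. Extend $g\in\mathbb Y$ by zero to $(-T,0)$. By Lemma 6, $P^*w\mapsto\langle w,g\rangle$ is a bounded functional on a subspace of $L^2_tH^{52}$. Extend it by continuity, and by zero on the orthogonal complement. This gives $\sigma\in L^2_tH^{-52}$, linear in $g$, with $P\sigma=g$ and norm at most $n^C\|g\|$.

The leading term of $BM$ is $-k^4\partial_\theta^4$. By (15), commutator estimates and interpolation give Gårding's inequality
$$\langle BM\sigma,\sigma\rangle_{H^j}\le-c\|\sigma\|_{H^{j+2}}^2+n^{C_1}\|\sigma\|_{H^j}^2\qquad(|j|\le60).$$
So the forward Cauchy problem for $P+n^{C_1}$, with zero data, is uniquely solvable and maps $L^2_tH^{j-2}$ boundedly to $L^2_tH^{j+2}$. For a time cutoff $\chi$ vanishing near $-T$,
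$$(P+n^{C_1})(\chi\sigma)=\chi g+(\chi_t+n^{C_1}\chi)\sigma .$$
Use nineteen nested cutoffs, each equal to $1$ for $t\ge-T+1$. Each gains four derivatives at the cost of a factor $n^C$, so we reach $L^2_tH^{24}$. The equation then bounds $\sigma_t$ in $\mathbb Y$. ∎

### 5.4. The exact solution

The function $\rho=\rho_a+\sigma$ solves (5) if
$$P\sigma=-R+\mathcal N(\sigma),\qquad\mathcal N(\sigma)=B\big[F(\rho_a+\sigma)-F(\rho_a)-M\sigma\big].$$
We need $\sigma$ to decay in $\theta$. Put $\sigma=\phi/W$, with $W=1+\theta^2/\Lambda^2$. It suffices to solve
$$\phi=\mathcal S\big(\mathcal K\phi-WR+W\mathcal N(\phi/W)\big),\qquad\mathcal K=P-WPW^{-1}. \tag{18}$$

Every coefficient of $\mathcal K$ contains a factor $W\partial_\theta^j(W^{-1})$ with $j\ge1$. These factors and their derivatives are $O(1/\Lambda)$. Hence $\|\mathcal K\|_{\mathbb X\to\mathbb Y}\le n^C/\Lambda$. Choose $\Lambda$ to be a power of $n$, independent of $J$, such that $\|\mathcal S\mathcal K\|\le\frac14$.

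By (14), $\|WR\|_{\mathbb Y}\le n^{C-2J}$. The term $\mathcal N$ vanishes to second order and contains at most four derivatives in total, and $\rho_a\ge cn^{-3}$. So Sobolev product estimates give
$$\|W\mathcal N(\phi/W)-W\mathcal N(\tilde\phi/W)\|_{\mathbb Y}\le n^C(\|\phi\|_{\mathbb X}+\|\tilde\phi\|_{\mathbb X})\|\phi-\tilde\phi\|_{\mathbb X}$$
on the ball of radius $n^{-4}$.

Now fix $J$ sufficiently large. Then (18) is a contraction on a ball of radius $n^{C-2J}$, and its solution satisfies
$$|\partial_\theta^j\sigma|\le n^{-100}(1+\theta^2)^{-1}\qquad(j\le20). \tag{19}$$
Thus $\rho$ and $1/\rho$ are positive and bounded. By interior parabolic regularity, $\rho$ is smooth with all derivatives bounded for $t\ge-T/2$.

It remains to check (a)–(c).

**(a)** We have $\rho_a\le C$, and
$$\int\big(|\rho_a''|+\rho_a'^2\big)\,d\theta\preceq\int v^{-3/2}\lambda^{-2}dz\le C/n .$$
For the last inequality, split the integral at $\lambda=n$ and use $v\ge cn^2$ where $\lambda\le n$. Together with (19), this proves (a).

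**(b)** At $t=-T/2$, (13) gives $|\partial_zy_J|\preceq n^{-2}\sqrt T\lambda^{-2}$. By (10) and (11), $\rho_a\ge c$ and
$$\rho_a'\ge c\sqrt T\lambda^{-2}\ge cn^{-6}(1+\theta^2)^{-1}.$$
By (19), $\rho'>0$ everywhere.

**(c)** At $t=0$ we have $\rho_a=v^{-1/2}$. Let $\mathcal J$ correspond to $|z|\le n^2$. Then
$$|\mathcal J|=\int_{-n^2}^{n^2} v\,dz\ge cn^5,\qquad\int_{\mathcal J}\rho_a\,d\theta=\int_{-n^2}^{n^2}\sqrt v\,dz\le Cn^2,\qquad\int_{\mathcal J}\rho_a^2\,d\theta=2n^2 .$$
For the middle estimate, note that the two Gaussians have heights $n^2$ and $n^6$, and widths $n$ and $n^{-1}$. Outside $\mathcal J$ we have $v\le5$. Now (15) and (19) give (c). ∎
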